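\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\let\le=\leqslant
\let\ge=\geqslant
\newcommand\inv{^{-1}}
\newcommand\DD{\mathcal D}
\newcommand\HH{\mathcal H}
\newcommand\PP{\mathcal P}
\newcommand\RR{\mathbb R}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sal{\operatorname{Sal}}

\begin{document}

\title{Convex subsets of Artin--Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce convex subsets in an arbitrary Artin--Tits group, generalizing the intervals of the Garside lattice. We prove that every nonempty convex subset spans a contractible subcomplex of the universal cover of the Salvetti complex. For the whole group this is the $K(\pi,1)$ conjecture, of which we obtain a short proof. We also show that a word representing~$1$ can be emptied without leaving its convex hull, using special transformations and insertions of factors~$ss\inv$. The conjecture of Dehornoy and Godelle that no insertion at all is needed remains open.
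\end{abstract}

\maketitle

An Artin--Tits group is given by a finite set~$S$ of generators and, for some pairs $s,t$, one relation
\[
sts\cdots = tst\cdots
\]
with $m_{st}$ letters on each side. Dehornoy and Godelle~\cite{DG} conjectured that these groups retain a trace of hyperbolicity, which they call Property~H: every word representing~$1$ can be emptied by \emph{special transformations}, that is, by free reduction, positive and negative relations, and subword reversing. They proved it in type~FC. It also holds in sufficiently large type~\cite{GR}, and it is equivalent to a padded form of the semi-convergence of multifraction reduction~\cite{DHR}. The $K(\pi,1)$ conjecture and the word problem were recently settled in all types~\cite{O1,O2}. Those results say that loops and spheres can be filled. Property~H asks where a filling can be found.

This paper deals with the latter question. In spherical type, the answer comes from the Garside lattice: everything can be filled inside the smallest interval that contains it. In general the bounds of that interval do not exist in the group. We use instead a family of \emph{half-spaces}, which includes the translates of the positive and negative monoids, and we call \emph{convex} an arbitrary intersection of half-spaces. No special transformation can take a path out of a convex set. Our main result, Proposition~\ref{P:Main}, is that \emph{every nonempty convex subset of every Artin--Tits group is contractible}. The $K(\pi,1)$ theorem of~\cite{O1} is the case of the whole group. We deduce a Helly theorem, and the same method shows that a word representing~$1$ can be emptied inside its convex hull (Proposition~\ref{P:Words}). That derivation may still insert factors~$ss\inv$ inside the hull, so we do \emph{not} prove the conjecture of~\cite{DG}.

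Half-spaces are defined through the categorical action of Khovanov--Seidel~\cite{KS} and Heng--Licata~\cite{HL}, in the form given in~\cite{O2}. The existence of this action is the only result we take from~\cite{O1,O2}, but the idea of filtering spherical cosets by a harmonic height is that of~\cite{O1}. What is new is the local analysis of Section~\ref{S:Local}. It applies to arbitrary objects and inside intervals bounded on both sides, and it replaces the two-point estimate and the isolated-layer obstruction of~\cite{O1} by an argument of letter deletion. Lemmas~\ref{L:Reduced} and~\ref{L:Divide} adapt ideas of Brav and Thomas~\cite{BT}, and Lemma~\ref{L:Apartment} is modelled on the polytopes of~\cite{BKT}.

Section~\ref{S:Convex} introduces convex sets and states the results. Section~\ref{S:Local} studies one spherical coset. Contractibility is established in Section~\ref{S:Global}. In Section~\ref{S:Words} we return to words, and explain what is still missing for Property~H.

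\section{Convex sets}\label{S:Convex}

We fix notation in Subsection~\ref{SS:Special} and describe the action in Subsection~\ref{SS:Action}. Half-spaces and the main statements come in Subsection~\ref{SS:Half}.

\subsection{Cosets and special transformations}\label{SS:Special}

We fix a Coxeter matrix on a finite nonempty set~$S$, and denote by $G$, $M$, $W$ the associated Artin--Tits group, Artin--Tits monoid and Coxeter group. For $T\subseteq S$, we write $G_T$, $M_T$, $W_T$ for the parts generated by~$T$. We identify an element of~$W$ with its positive lift, called a \emph{simple} element. If $W_T$ is finite, then $T$ is \emph{spherical}, $\Delta_T$ is the longest element of~$W_T$, and the sets $y=gG_T$ are \emph{spherical cosets} of \emph{type}~$T$.

The following facts are classical~\cite{BrS,Del,VdL}. An inclusion of cosets implies the inclusion of their types. The relation $k\le k'$ defined by $k\inv k'\in M_T$ makes a spherical coset of type~$T$ a lattice with finite intervals, and $[g,g\Delta_T]$ is a copy of the weak order of~$W_T$. Call a sublattice \emph{full} if it contains every element lying between two of its elements. Then every smaller coset is a full sublattice.

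The \emph{special transformations} of~\cite{DG} act on words in $S\cup S\inv$. Type~$0$ deletes a factor $s\inv s$ or~$ss\inv$. Type~$1$ replaces $v$ with~$v'$, or $v\inv$ with~$v'^{-1}$, where $v=v'$ is a defining relation. Type~$2$ replaces $v\inv v'$ with~$uu'^{-1}$ where $vu=v'u'$ is a defining relation, or $vv'^{-1}$ with~$u\inv u'$ where $uv=u'v'$ is one, the words $v,v'$ being nonempty. A word read from an element of~$G$ traces a path in the Cayley graph, and we identify the two.

\begin{lemm}[{\cite[Section 1.3]{DG}}]\label{L:Meet}
A path from $h$ to~$h'$ inside a spherical coset can be changed by special transformations into a path that goes down from~$h$ to~$h\wedge h'$ and then up to~$h'$.
\end{lemm}

The universal cover of the Salvetti complex~\cite{Sal} is a regular cell complex with vertex set~$G$. For each $g$ in~$G$ and each spherical~$T$, it has one cell of dimension~$|T|$ whose vertices are the elements of~$[g,g\Delta_T]$. For $X\subseteq G$, we denote by~$\Sal(X)$ the union of the cells all of whose vertices lie in~$X$.

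\subsection{The action}\label{SS:Action}

Let $C$ be the matrix with $C_{ss}=2$ and $C_{st}=-2\cos(\pi/m_{st})$, the latter being $-2$ for $m_{st}=\infty$. The group~$W$ acts on~$\RR^S$, with basis~$(\alpha_s)$, by $s\cdot p=p-(Cp)_s\alpha_s$. Inequalities between vectors are coordinatewise.

\begin{prop}[{\cite[Sections 4--5]{HL}, \cite[Section 2]{O2}}]\label{P:Action}
There are a triangulated category~$\DD$, a bounded $t$-structure on~$\DD$ with a heart~$\HH$ of finite length, and autoequivalences $R_g$, $g\in G$, satisfying $R_{gh}\cong R_hR_g$, with the following properties. Each simple object of~$\HH$ has a \emph{color} in~$S$ and a \emph{weight} in a finite set of positive reals, and every color occurs. For $N$ in~$\HH$, let $d(N)\in\RR^S$ record the total weight of the composition factors of each color.

\noindent{\rm(i)} For all $s$ and~$Z$, there is an exact triangle $R_sZ\to Z\to Z'$ in which all composition factors of the cohomology of~$Z'$ have color~$s$.

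\noindent{\rm(ii)} The map $E\mapsto R_sE[-1]$ permutes the isomorphism classes of simple objects of color~$s$.

\noindent{\rm(iii)} The vector $\chi(Z)=\sum_j(-1)^jd(H^jZ)$ satisfies $\chi(R_sZ)=s\cdot\chi(Z)$.

\noindent{\rm(iv)} For simple objects $E,E'$ of the same color, there is an exact functor $\Theta:\DD\to\DD$ that commutes with every~$R_g$ up to isomorphism, sends each simple object to a finite direct sum of simple objects of the same color, and is such that $E'$ is a summand of~$\Theta E$.
\end{prop}

In the notation of~\cite{O2}, $\DD$ is the homotopy category of bounded complexes of the graded projectives~$P_{s,L}$ with $s\in S$, and $\HH$ is the usual heart of linear complexes. Its simple objects are the $P_{s,L}\langle j\rangle[j]$, of color~$s$ and weight~$\dim L$. The functor~$R_g$ is the inverse of the tensor product with~$B_g$. Point~(i) is the description of~$B_s$ as an evaluation cone, and (ii) and~(iii) follow by evaluating this cone on the projectives. The functor~$\Theta$ is a tensor product on the labels~$L$, followed by a shift $\langle j\rangle[j]$.

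These properties are preserved when $\DD$ is replaced with its opposite and each~$R_s$ with~$R_s\inv$. So every statement below has a \emph{dual}, in which the automorphism $s\mapsto s\inv$ of~$G$ is applied. An object of~$\HH$ is \emph{supported on~$T$} if the colors of its composition factors lie in~$T$. An \emph{$s$-subobject} is a simple subobject of color~$s$, and similarly for an \emph{$s$-quotient}.

\begin{lemm}\label{L:Basic}
{\rm(i)} For $t\ne s$, we have $d_t(H^jR_sZ)=d_t(H^jZ)$ for all $Z$ and~$j$.

\noindent{\rm(ii)} For $N$ in~$\HH$, the object $R_sN$ lies in~$\DD^{[-1,0]}$, and it lies in~$\HH$ if and only if $N$ has no $s$-subobject. Dually, $R_s\inv N$ lies in~$\DD^{[0,1]}$, and it lies in~$\HH$ if and only if $N$ has no $s$-quotient.

\noindent{\rm(iii)} The functor $\Sigma_s=H^0R_s$ is right exact on~$\HH$, and $\Sigma_sN$ has no $s$-quotient. If $N$ has no $s$-quotient, then $N$ is a quotient of~$\Sigma_sN$.
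\end{lemm}

\begin{proof}
By Proposition~\ref{P:Action}(i), the maps $H^jR_sZ\to H^jZ$ have their kernel and cokernel supported on~$\{s\}$. This gives~(i) and the last assertion of~(iii). It also shows that $H^jR_sN$ is supported on~$\{s\}$ for $j\ne0$. For $E$ simple of color~$s$, write $R_s\inv E=E'[-1]$. Then
\begin{align*}
\Hom(E[j],R_sN)&=\Hom(E'[j-1],N),\\
\Hom(R_sN,E[-j])&=\Hom(N,E'[-j-1]).
\end{align*}
The first space vanishes for $j\ge2$, and detects the $s$-subobjects of~$N$ for $j=1$. The second one vanishes for $j\ge0$. The remaining assertions follow.
\end{proof}

For $u=s_1\cdots s_n$ in~$M$, we put $\Sigma_u=\Sigma_{s_n}\cdots\Sigma_{s_1}$, which is~$H^0R_u$ on~$\HH$.

\begin{lemm}\label{L:Reduced}
Let $w$ be a simple element and $E$ be a simple object of color~$s$.

\noindent{\rm(i)} If $\ell(ws)>\ell(w)$, then $R_w\inv E\in\HH$. If $\ell(sw)>\ell(w)$, then $R_wE\in\HH$.

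\noindent{\rm(ii)} We have $R_w\HH\subseteq\DD^{[-1,0]}$ and $R_w\inv\HH\subseteq\DD^{[0,1]}$.

\noindent{\rm(iii)} If $T$ is spherical and contains~$s$, then $R_{\Delta_T}E\in\HH[1]$.
\end{lemm}

\begin{proof}
In (i) and~(ii) the two assertions are dual. We prove the first ones, by induction on~$\ell(w)$.

(i) Let $t$ be a last letter of~$w$, and write $w=w_1w_2$ with $w_1$ shortest in~$wW_{\{s,t\}}$. By induction, $R_{w_1}\inv$ sends the objects of~$\HH$ supported on~$\{s,t\}$ into~$\HH$. So we may assume that $w$ is an alternating word in~$s,t$ that ends with~$t$ and has length less than~$m_{st}$. Write $w=rw'$ with $r\in\{s,t\}$. By induction $E_0=R_{w'}\inv E$ lies in~$\HH$, and we must show that it has no $r$-quotient. This is clear if $w'$ is empty.

Otherwise, let $r'\ne r$ be the first letter of~$w'$. As $R_{r'}E_0$ lies in~$\HH$, the object~$E_0$ has no $r'$-subobject, so it has an $r$-subobject. If it also had an $r$-quotient, Proposition~\ref{P:Action}(iv) would give a map $\Theta E_0\to E_0$ whose image is simple of color~$r$. Applying~$R_{w'}$, we get a nonzero map $\Theta E\to E$, which is a split epimorphism. So $E_0$ would be simple of color~$r$. This means $w'\cdot\alpha_s=\alpha_r$, which is impossible for $\ell(w)<m_{st}$.

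(ii) Assume $\ell(ws)>\ell(w)$ and $R_wN\in\DD^{[-1,0]}$ with $N\in\HH$. If $R_{ws}N$ is not in~$\DD^{[-1,0]}$, then $H^{-1}R_wN$ has an $s$-subobject~$E$. Hence $\Hom(R_w\inv E[1],N)$ is nonzero, contradicting~(i).

(iii) The object $\Sigma_{\Delta_T}E$ is supported on~$T$. It has no $t$-quotient for $t\in T$, since $\Delta_T$ can be written with last letter~$t$. So it is zero, and (ii) concludes.
\end{proof}

\begin{lemm}\label{L:Divide}
Let $u\in M$ and let $E$ be simple of color~$t$. If $\Sigma_uE=0$, then $t$ left-divides~$u$. Dually, if $H^0R_u\inv E=0$, then $t$ right-divides~$u$.
\end{lemm}

\begin{proof}
We use induction on the length of~$u$, which is not zero. Let $s$ be a first letter of~$u$. We may assume $s\ne t$. Let $\pi_j$ be the alternating word $sts\cdots$ of length~$j$, and assume $u=\pi_ju'$ with $1\le j<m_{st}$. By Lemma~\ref{L:Reduced}(i), $\Sigma_{\pi_j}E$ is nonzero. It is supported on~$\{s,t\}$ and has no quotient whose color is the last letter of~$\pi_j$. So it has a simple quotient of the other color, which is killed by~$\Sigma_{u'}$. By induction, $\pi_{j+1}$ left-divides~$u$. Hence $m_{st}$ is finite and $\pi_{m_{st}}$ left-divides~$u$, and so does~$t$.
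\end{proof}

\subsection{Half-spaces}\label{SS:Half}

\begin{defi}
The \emph{half-spaces} of~$G$ are the sets
\[
U(Z)=\{g\in G\mid R_gZ\in\DD^{\le0}\}\quad\text{and}\quad V(Z)=\{g\in G\mid R_gZ\in\DD^{\ge0}\},
\]
for $Z$ in~$\DD$. A subset of~$G$ is \emph{convex} if it is an intersection of half-spaces. The \emph{hull} of a subset is the smallest convex set that includes it. The hull of a word is that of the vertices of the path it traces from~$1$.
\end{defi}

Left translates of half-spaces are half-spaces. By Lemma~\ref{L:Basic}, if $g$ lies in~$U(Z)$, then so does~$gs$, and $gs\inv$ does if and only if $H^0R_gZ$ has no $s$-quotient. Dually, if $g$ lies in~$V(Z)$, then so does~$gs\inv$, and $gs$ does if and only if $H^0R_gZ$ has no $s$-subobject.

For $T\subseteq S$, let $E_T$ be a direct sum of simple objects, one for each color in~$T$, and put $U_T=U(E_T)$ and $V_T=V(E_T)$. By Proposition~\ref{P:Action}(iv), $g$ lies in~$U_T$ if and only if $R_g$ sends every object of~$\HH$ supported on~$T$ into~$\DD^{\le0}$. The set~$U_T$ contains~$1$ and contains no~$t\inv$ with $t\in T$.

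\begin{lemm}\label{L:Stable}
Let $X$ be convex. A special transformation changes a path in~$X$ into a path in~$X$, and $X$ meets each spherical coset in a full sublattice, possibly empty.
\end{lemm}

\begin{proof}
By duality we may assume $X=U(Z)$. Let $T$ be spherical, and assume that $g$ and all $gt\inv$ with $t\in T$ lie in~$X$. We claim that $g\Delta_T\inv$ lies in~$X$. Otherwise the highest cohomology of $R_{\Delta_T}\inv R_gZ$ is in some degree $j\ge1$ and is supported on~$T$. If $E$ is a simple quotient of it, then $\Hom(R_gZ,R_{\Delta_T}E[-j])\ne0$. By Lemma~\ref{L:Reduced}(iii), this forces $j=1$ and gives a $t$-quotient of~$H^0R_gZ$ with $t\in T$, a contradiction.

A transformation of type~$1$ or~$2$ takes place in a $2$-cell. Either the old path contains the least vertex of that cell, or it contains the greatest vertex and its two neighbours, and the claim applies. In both cases the whole cell lies in~$X$.

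Finally, the trace of~$X$ on a spherical coset is an upper set. Applying Lemma~\ref{L:Meet} to a path from $h$ to~$h'$ through~$h\vee h'$ shows that it is closed under meets.
\end{proof}

We can now state the results. They hold for every finite Coxeter matrix.

\begin{prop}\label{P:Main}
For every nonempty convex subset~$X$ of~$G$, the complex $\Sal(X)$ is contractible.
\end{prop}

\begin{prop}\label{P:Words}
Every word that represents~$1$ in~$G$ can be transformed into the empty word by special transformations and insertions of factors~$ss\inv$ with $s\in S$, in such a way that all intermediate paths stay in the hull of the initial word.
\end{prop}

We shall see in Corollary~\ref{C:Helly} that the cones $gM$ and~$gM\inv$ are half-spaces. With Lemma~\ref{L:Stable}, this shows that, in spherical type, the hull of a finite set is the interval between its meet and its join.

\section{Inside a spherical coset}\label{S:Local}

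In this section we fix an object~$Z$ of~$\DD$, and put
\[
U=U(Z),\qquad N(g)=H^0R_gZ,\qquad d(g)=d(N(g)).
\]
For $g\in U$ and $u\in M$, we have $N(gu)=\Sigma_uN(g)$. We introduce active letters in Subsection~\ref{SS:Active}. In Subsections~\ref{SS:Negative} and~\ref{SS:Null}, we use them to describe the part of a spherical coset where $d$ is below its harmonic value.

\subsection{Active letters}\label{SS:Active}

\begin{defi}
A letter $t\in S$ is \emph{active} at $g\in U$ if $N(g)$ has a $t$-quotient. A positive word $t_1\cdots t_n$ is \emph{active from~$g$} if each~$t_i$ is active at $gt_1\cdots t_{i-1}$. A nonempty full sublattice~$I$ of a spherical coset of type~$T$ is \emph{saturated} if $I\subseteq U$ and $kt\in I$ whenever $t\in T$ is active at $k\in I$.
\end{defi}

\begin{lemm}\label{L:Active}
{\rm(i)} For $g\in U$, every positive word~$u$ has a subword~$u'$, obtained by deleting letters, that is active from~$g$ and satisfies $d(gu')\le d(gu)$.

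\noindent{\rm(ii)} Assume that $g\le b$ holds in a spherical coset of type~$T$, with $g\in U$, and that no letter of~$T$ is active at~$b$. Then $gu\le b$ for every word~$u$ in~$T$ that is active from~$g$. No letter of~$T$ is active at~$g\Delta_T$.

\noindent{\rm(iii)} Let $X$ be a convex set that meets $U(Z[-1])$. If $t$ is active at $g\in X\cap U$, then $gt\in X$.
\end{lemm}

\begin{proof}
(i) We construct~$u'$ letter by letter so that $N(gu')$ is a quotient of~$N(gu)$. If the next letter is~$t$, then $N(gu't)$ is a quotient of~$N(gut)$ by right exactness. If $t$ is not active at~$gu'$, then $N(gu')$ is in turn a quotient of~$N(gu't)$ by Lemma~\ref{L:Basic}(iii), and we delete~$t$.

(ii) Let $E$ be a $t$-quotient of~$N(g)$ with $t\in T$. Then $\Sigma_{g\inv b}E$ is a quotient of~$N(b)$ supported on~$T$, so it is zero. Lemma~\ref{L:Divide} gives $gt\le b$, and we iterate. The last assertion follows from Lemma~\ref{L:Basic}(iii).

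(iii) Otherwise there is a half-space $V(Z')$ that includes~$X$ and misses~$gt$. Then $H^0R_gZ'$ has a $t$-subobject, whereas $N(g)$ has a $t$-quotient. So, for a suitable~$\Theta$, there is a nonzero map $\Theta N(g)\to H^0R_gZ'$. As $\Theta R_gZ$ lies in~$\DD^{\le0}$ and $R_gZ'$ lies in~$\DD^{\ge0}$, we obtain $\Hom(\Theta Z,Z')\ne0$. But for $g_0$ in $X\cap U(Z[-1])$, we have $R_{g_0}\Theta Z\in\DD^{\le-1}$ and $R_{g_0}Z'\in\DD^{\ge0}$, so this space is zero.
\end{proof}

\subsection{Negative faces}\label{SS:Negative}

Let $y$ be a spherical coset of type~$T$. The coordinates of~$d(k)$ outside~$T$ do not depend on $k\in y$. The submatrix~$C_T$ is positive definite and its inverse has nonnegative entries. So there is a unique vector $p=p(y)$ that has these coordinates outside~$T$ and satisfies $(Cp)_t=0$ for $t\in T$. This \emph{harmonic vector} is nonnegative and fixed by~$W_T$. For $k\in y$, we put $v(k)=d(k)-p$, an element of~$\RR^T$.

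A \emph{face} of~$y$ is a coset $kG_J\subseteq y$ with $J\subsetneq T$. We view it as a simplex whose vertices are the cosets $kG_{T\setminus\{t\}}$ for $t\in T\setminus J$, and we give such a vertex the \emph{value}~$v_t(k)$. A face is \emph{negative} if all its vertices have negative values, and \emph{null} if they all have value zero. For $I\subseteq y$, we denote by~$K(I)$ the complex of the negative faces that meet~$I$.

\begin{prop}\label{P:Local}
Let $I$ be a saturated subset of~$y$.

\noindent{\rm(i)} The complex $K(I)$ is empty or contractible.

\noindent{\rm(ii)} If $K(I)$ is not empty, then every null face that meets~$I$ contains an element~$k$ of~$I$ such that $v(k)$ has a negative coordinate.
\end{prop}

Write $\Delta$ for~$\Delta_T$, and let $(\omega_t)$ be the basis dual to~$(\alpha_t)_{t\in T}$. For $g\in y$, the map $wW_J\mapsto gwG_J$ identifies the Coxeter complex of~$W_T$, drawn in the dual of~$\RR^T$, with the complex of faces that meet $[g,g\Delta]$. We call it the \emph{apartment} of~$g$.

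\begin{lemm}\label{L:Apartment}
For $g\in y\cap U$ and $x$ in the dual of~$\RR^T$, put
\[
F_g(x)=\max_A\,\langle x,v(g)-d(A)\rangle,
\]
where $A$ ranges over the subobjects of~$N(g)$ supported on~$T$. Then $F_g$ is convex, it is linear on each chamber, and $F_g(w\omega_t)=v_t(gw)$ for $w\in W_T$ and $t\in T$.
\end{lemm}

\begin{proof}
Put $N=N(g)$. For every~$A$, right exactness and Lemma~\ref{L:Reduced}(ii) give
\[
d(\Sigma_wN)\ge d(\Sigma_w(N/A))\ge\chi(R_w(N/A))=w\inv\cdot d(N/A).
\]
It suffices to find one~$A$, depending on~$w$, for which equality holds. Applying $R_w\inv$ to the truncation triangle of~$R_wN$ gives a triangle $A\to N\to B$ with $R_wB=\Sigma_wN$. By Lemma~\ref{L:Reduced}(ii), we have $A\in\DD^{[-1,0]}$ and $B\in\DD^{[0,1]}$. The long exact sequence then shows that $A$ and~$B$ lie in~$\HH$, with $B=N/A$. Finally $A$ is supported on~$T$, because $H^{-1}R_wN$ is.
\end{proof}

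\begin{proof}[Proof of Proposition~\ref{P:Local}{\rm(i)}]
Assume first $c\in y\cap U$ and $c\le c'\le c\Delta$. The chambers of $[c,c']$ form a convex cone in the apartment of~$c$. The part of this cone where $F_c<0$ is convex and misses~$0$, and its trace on the unit sphere deformation retracts onto $K([c,c'])$. So $K([c,c'])$ is empty or contractible.

By Lemma~\ref{L:Active}(ii), active words in~$T$ have bounded length. Hence $I$ is a directed union of intervals $[a,b]$ such that no letter of~$T$ is active at~$b$. We prove that $K([a,b])$ is empty or contractible by induction on the length of~$a\inv b$. Put $b'=b\wedge a\Delta$. By the first paragraph, it is enough to show that $K([a,b'])\subseteq K([a,b])$ is a homotopy equivalence.

Let $L$ be the set of the letters~$t$ with $at\le b$. The complex $K([a,b])$ is covered by $K(\{a\})$ and the complexes $K([at,b])$ for $t\in L$. The same holds with $b'$ in place of~$b$. We compare the intersections in these two covers. Let $J$ be a nonempty subset of~$L$, and put $c=a\Delta_J$. As faces are closed under joins, the complexes $K([at,b])$ with $t\in J$ intersect in $K([c,b])$, and similarly for~$b'$. Intersecting further with~$K(\{a\})$ gives in both cases the negative faces $aG_{J'}$ with $J'\supseteq J$. It remains to consider
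\[
K([c,b'])\subseteq K([c,b]).
\]
Each of these is empty or contractible, by the first paragraph and by induction respectively. Assume that the second one is not empty. By Lemma~\ref{L:Active}(i), there is a word~$u$ in~$T$, active from~$c$, such that $v(cu)$ has a negative coordinate. By Lemma~\ref{L:Active}(ii), we have $cu\le b$ and $cu\le a\Delta$, so the first one is not empty either. The inclusion is thus a homotopy equivalence on every intersection, and therefore on the union.
\end{proof}

\subsection{Null faces}\label{SS:Null}

Fix $a\in y\cap U$. We call a null face that meets~$aM_T$ \emph{inert} if $v(k)\ge0$ holds for each of its elements~$k$ lying in~$aM_T$.

\begin{lemm}\label{L:Inert}
If there is an inert face, then $v(k)\ge0$ for every $k\in aM_T$.
\end{lemm}

\begin{proof}
We use induction on~$|T|$. Let $\sigma\subsetneq\sigma'$ be null faces that meet~$aM_T$. If $\sigma'$ is inert, so is~$\sigma$. Conversely, we have $p(\sigma')=p$, and $\sigma'\cap aM_T$ is the set of the elements of~$\sigma'$ above some~$a'$. So the induction hypothesis applies to~$\sigma'$, and $\sigma'$ is inert if $\sigma$ is. Thus inertness is constant on each connected component of the complex of null faces meeting~$aM_T$.

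Choose an inert vertex $z=hG_{T\setminus\{r\}}$ with $h\in aM_T$ and $a\inv h$ as short as possible. Write $h=gw$, where $w$ is a longest simple right-divisor of~$a\inv h$. The convex function~$F_g$ vanishes at~$w\omega_r$ and is nonnegative near that point. Hence $F_g\ge0$ everywhere. If $g=a$, then $v\ge0$ on $[a,a\Delta]$, and therefore on~$aM_T$ by Lemma~\ref{L:Active}(i) and~(ii). We show that $g\ne a$ is impossible.

Let $t$ be a last letter of~$a\inv g$. The maximality of~$w$ gives $w=tw'$ with $w'$ simple. As $t$ is not active at~$g$, the object $N(gw')$ is a quotient of~$N(h)$. So the vertex $z'=gw'G_{T\setminus\{r\}}$ has value at most~$0$, hence exactly~$0$. By the choice of~$h$, it is not inert.

The zero set of~$F_g$ is a convex cone and a union of faces. It contains $z$ and~$z'$, and does not connect them on the sphere. So it is a line with ends $z$ and~$z'$. These ends are exchanged by the reflection~$t$, so the line is spanned by the linear form $q\mapsto(Cq)_t$. This form therefore vanishes on every vector $v(g)-d(A)$ of Lemma~\ref{L:Apartment}, hence on every~$d(A)$. Using a composition series, we deduce that every~$A$ is supported on the set~$T'$ of the letters $s\in T$ with $m_{st}=2$. As $F_g\ge0$, the vector $v(g)$ is a convex combination of the vectors~$d(A)$, so it is supported on~$T'$ too. Hence $F_g$ vanishes on the span of the~$\omega_s$ with $s\in T\setminus T'$.

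Since the zero set is a line, we obtain $T'=T\setminus\{t\}$. Then $r=t$, the letter~$t$ is central in~$G_T$, and $z=z't$. For $k\in z'\cap aM_T$, we have $v_t(k)=0$, and $v_s(k)=v_s(kt)\ge0$ for $s\ne t$. So $z'$ is inert, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Local}{\rm(ii)}]
Let $\sigma$ be a null face of type~$J$ that meets~$I$. Choose $a\in I$ below an element of $\sigma\cap I$ and below an element of~$I$ where $v$ has a negative coordinate. By Lemma~\ref{L:Inert}, $\sigma$ is not inert. The least element~$a'$ of $\sigma\cap aM_T$ lies in~$I$, as $I$ is full. By Lemma~\ref{L:Active}(i), some word~$u$ in~$J$ that is active from~$a'$ is such that $v(a'u)$ has a negative coordinate. As $I$ is saturated, $a'u$ lies in $\sigma\cap I$.
\end{proof}

\section{Contractibility}\label{S:Global}

The aim of this section is to establish Proposition~\ref{P:Main}. We pass to cosets and define heights in Subsection~\ref{SS:Height}, study the effect of cutting by one half-space in Subsection~\ref{SS:Cut}, and conclude in Subsection~\ref{SS:Conclusion}.

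\subsection{Heights}\label{SS:Height}

For $X\subseteq G$, let $\PP(X)$ be the poset of the spherical cosets that meet~$X$, ordered by inclusion. The next lemma adapts the comparison of Charney and Davis~\cite{ChD}.

\begin{lemm}\label{L:Cosets}
If $X$ is convex, then $\Sal(X)$ and $\PP(X)$ are homotopy equivalent.
\end{lemm}

\begin{proof}
Map the cell $[g,g\Delta_T]$ to~$gG_T$. By Quillen's Theorem~A~\cite{Qui}, it suffices to show that $\Sal(X\cap y)$ is contractible for $y\in\PP(X)$. By Lemma~\ref{L:Stable}, $X\cap y$ is a directed union of intervals~$[a,b]$. We remove the vertices of such an interval one by one, choosing each time a maximal one~$k\ne a$. The remaining cells that contain~$k$ are the cells $[k\Delta_J\inv,k]$, where $J$ is any set of letters that right-divide~$a\inv k$. So the link of~$k$ is a nonempty simplex, and removing~$k$ preserves the homotopy type.
\end{proof}

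We keep the notation of Section~\ref{S:Local}. The \emph{height} $\Phi(y)$ of a spherical coset is the sum of the coordinates of~$p(y)$. Since there are finitely many weights, only finitely many heights lie below any given bound.

Let $y$ have type~$T$ and put $p=p(y)$. If $z=kG_J$ is a face of~$y$, then $p(z)-p$ is the vector that vanishes outside~$T$, agrees with~$v(k)$ on $T\setminus J$, and is harmonic on~$J$. If $z\supseteq y$ has type~$T'$, then $p-p(z)$ is $C_{T'}\inv$ applied to the restriction of~$Cp$ to~$T'$. In these two cases we respectively obtain
\begin{align}
\Phi(z)-\Phi(y)&=\textstyle\sum_{t\in T\setminus J}c_t\,v_t(k),\label{E:Down}\\
\Phi(z)-\Phi(y)&=-\textstyle\sum_{u\in T'\setminus T}c_u\,(Cp)_u,\label{E:Up}
\end{align}
with positive coefficients that depend on the types. We shall also use the following fact:
\begin{equation}\label{E:Cartan}
\begin{gathered}
\text{if $T'$ is spherical, $Cp\ge0$ on~$T'$, and $(Cp)_u>0$,}\\
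\text{then $T'\cup\{u\}$ is spherical.}
\end{gathered}
\end{equation}
Indeed, let $\Gamma$ be the connected component of~$u$ in $T'\cup\{u\}$. The vector~$p$ is positive at~$u$, hence on all of~$\Gamma$, and $C_\Gamma(p|_\Gamma)$ is nonnegative and nonzero. So $C_\Gamma$ is positive definite by the Perron--Frobenius theorem.

For $I$ saturated in~$y$, let $L(y,I)$ be the poset of the spherical cosets that are comparable with~$y$, meet~$I$, and have smaller height than~$y$. It is the join of its part~$L^-$ below~$y$ and its part~$L^+$ above~$y$. Let $\overline L{}^+$ be the poset of the spherical cosets $z\supsetneq y$ with $\Phi(z)\le\Phi(y)$.

\begin{lemm}\label{L:Link}
{\rm(i)} The poset $L^-$ is empty or contractible. The poset $L^+$ is nonempty if and only if $Cp$ has a positive coordinate, and in that case $L^+$ and~$\overline L{}^+$ are contractible.

\noindent{\rm(ii)} Assume that $L(y,I)$ is nonempty. Let $y'$ be a spherical coset that is comparable with~$y$, meets~$I$, and has the same height as~$y$. Then some element of $L(y,I)$ is comparable with~$y'$.
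\end{lemm}

\begin{proof}
(i) By~\eqref{E:Down}, each element of~$L^-$ has a vertex of negative value. Sending it to the face spanned by all such vertices is an order-preserving retraction that enlarges cosets, and its image is the face poset of~$K(I)$. So Proposition~\ref{P:Local}(i) applies.

The cosets above~$y$ are determined by their types, and the criterion for $L^+\ne\emptyset$ follows from \eqref{E:Up} and~\eqref{E:Cartan}. Assume $(Cp)_u>0$. For $T'$ in~$\overline L{}^+$, put $T''=\{s\in T'\mid(Cp)_s\ge0\}$. The order-preserving maps
\[
T'\ \supseteq\ T''\ \subseteq\ T''\cup\{u\}\ \supseteq\ T\cup\{u\}
\]
take their values in~$\overline L{}^+$, again by \eqref{E:Up} and~\eqref{E:Cartan}. They contract~$\overline L{}^+$, and they preserve~$L^+$.

(ii) Let $T'$ be the type of~$y'$. Assume first $(Cp)_u>0$ for some~$u$. If $y'\subseteq y$, take the coset of type $T\cup\{u\}$ above~$y$. If $y'\supseteq y$ and $u$ can be chosen in~$T'$, take the same coset. Otherwise \eqref{E:Up} shows that $Cp$ vanishes on~$T'$, and we take the coset of type $T'\cup\{u\}$.

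Assume now $L^+=\emptyset$, so that $L^-$ and~$K(I)$ are nonempty. If $y'\supseteq y$, any element of~$L^-$ will do. If $y'$ is a face of~$y$ with a vertex of negative value, take that vertex. Otherwise $y'$ is null by~\eqref{E:Down}. Then Proposition~\ref{P:Local}(ii) gives $k\in y'\cap I$ and $t\in T'$ with $v_t(k)<0$, and we take $kG_{T'\setminus\{t\}}$.
\end{proof}

\subsection{Cutting by a half-space}\label{SS:Cut}

Let $X$ be convex, and put
\[
Y=X\cap U(Z),\qquad Y_0=X\cap U(Z[-1])=\{g\in Y\mid N(g)=0\}.
\]
We assume that $Y_0$ is nonempty. By Lemmas~\ref{L:Stable} and~\ref{L:Active}(iii), $Y\cap y$ is saturated for each $y\in\PP(Y)$. We call~$y$ \emph{stable} if $L(y,Y\cap y)$ is empty.

\begin{lemm}\label{L:Morse}
The inclusion $\PP(Y_0)\subseteq\PP(Y)$ is a homotopy equivalence onto a union of connected components. This union is all of~$\PP(Y)$ if and only if no coset of positive height is stable.
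\end{lemm}

\begin{proof}
The elements of~$\PP(Y_0)$ have height zero. Conversely, let $y\in\PP(Y)$ have type~$T$ and height zero. For $g\in Y\cap y$, the object $N(g)$ is supported on~$T$. A maximal word in~$T$ that is active from~$g$ therefore leads to an element of $Y_0\cap y$.

Well-order $\PP(Y)$ by increasing height, then by decreasing cardinality of the type, then arbitrarily. Starting from~$\PP(Y_0)$, we add the other cosets in this order. Each~$y$ is attached as a cone on the join of $L^-$ and~$\overline L{}^+$. If $y$ is not stable, this join is contractible by Lemma~\ref{L:Link}(i). If $y$ is stable, the join consists of cosets above~$y$ that have the same height as~$y$. They are all stable, by Lemma~\ref{L:Link}(ii) applied to each of them.

By induction, each stage is a disjoint union of two complexes. The first one includes~$\PP(Y_0)$ as a deformation retract. The second one contains all stable cosets of positive height added so far, and is empty if there are none.
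\end{proof}

\begin{lemm}\label{L:Finite}
If $X$ is a nonempty finite intersection of half-spaces, then $\PP(X)$ is connected.
\end{lemm}

\begin{proof}
The poset $\PP(G)$ is connected. Assume that $X$ is convex, that $\PP(X)$ is connected, and that $X$ meets~$U(Z)$. The set~$X$ is the increasing union of the sets $X\cap U(Z[n])$ for $n\ge0$. By Lemma~\ref{L:Morse} applied to the objects~$Z[n]$ with $n\ge1$, each inclusion in this chain is injective on the connected components of the associated posets. So $\PP(X\cap U(Z))$ is connected. The case of~$V(Z)$ is dual.
\end{proof}

\subsection{Arbitrary intersections}\label{SS:Conclusion}

We say that $X$ is \emph{bounded} if, for every object~$Z$, it is included in $U(Z[n])\cap V(Z[-n])$ for some~$n$. The hull of a finite set is bounded.

\begin{lemm}\label{L:Bounded}
If $X$ is bounded and convex and $H$ is a half-space that meets~$X$, then $\PP(X\cap H)\subseteq\PP(X)$ is a homotopy equivalence.
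\end{lemm}

\begin{proof}
By duality and by the chain used in the previous proof, it suffices to show that, in the setting of Lemma~\ref{L:Morse}, no coset $y\in\PP(Y)$ of positive height is stable. Let $T$ be the type of~$y$ and choose $h\in Y\cap y$. We may assume that $Cp(y)$ has no positive coordinate.

As $X$ is bounded, there is~$n$ such that $R_{h\inv k}$ sends $\DD^{\le-n}$ into~$\DD^{\le0}$ for every $k\in X$. Put $c=h\Delta_T^{-n}$. By Lemma~\ref{L:Reduced}(iii), we have $X\subseteq cU_T$. The set $cU_T\cap y$ is a full sublattice that contains~$c$ and no~$ct\inv$ with $t\in T$, so $c$ is its least element.

Consider the finite intersections~$Y'$ of half-spaces that satisfy $Y\subseteq Y'\subseteq U(Z)\cap cU_T$. Each $Y'\cap y$ has a least element, which lies in the finite interval~$[c,h]$. Choose~$Y'$ so that this element~$a$ is maximal. Cutting $Y'$ by one more half-space that includes~$Y$ cannot change~$a$, so $a$ lies in~$Y$.

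By Lemma~\ref{L:Finite}, $\PP(Y')$ is connected. By Lemma~\ref{L:Morse}, $y$ is not stable for~$Y'$, so $v$ has a negative coordinate at some element of~$aM_T$. By Lemma~\ref{L:Active}(i), this also happens at some~$au$ with $u$ active from~$a$. As $Y\cap y$ is saturated, it contains~$au$. So $y$ is not stable for~$Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Main}]
A convex set is the directed union of the hulls of its finite subsets. So we may assume that $X$ is bounded and, after translating, that it contains~$1$. By Lemmas~\ref{L:Finite} and~\ref{L:Cosets}, $\Sal(U_S\cap V_S)$ is connected. It contains~$1$ and no neighbour of~$1$, so $U_S\cap V_S=\{1\}$. Two applications of Lemma~\ref{L:Bounded} give
\[
\PP(X)\simeq\PP(X\cap U_S)\simeq\PP(X\cap U_S\cap V_S)=\PP(\{1\}).
\]
The last poset has a least element, and we conclude using Lemma~\ref{L:Cosets}.
\end{proof}

\section{Back to words}\label{S:Words}

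We prove Proposition~\ref{P:Words} in Subsection~\ref{SS:Push}, and derive a Helly theorem in Subsection~\ref{SS:Helly}. Subsection~\ref{SS:Further} discusses the remaining insertions.

\subsection{Pushing a path into a half-space}\label{SS:Push}

By a \emph{move}, we mean a special transformation or the insertion of a factor~$ss\inv$ with $s\in S$.

\begin{lemm}\label{L:Move}
Let $Y$ be convex, let $y$ be a spherical coset, and let $\gamma,\gamma'$ be paths from $h$ to~$h'$ in $Y\cap y$. If all vertices of~$\gamma'$ lie above $a=h\wedge h'$, then $\gamma$ can be changed into~$\gamma'$ by moves that stay in $Y\cap y$.
\end{lemm}

\begin{proof}
Let $k_0,\dots,k_m$ be the vertices of~$\gamma'$, and let $u_j$ be a positive word that represents~$a\inv k_j$. By Lemmas~\ref{L:Meet} and~\ref{L:Stable}, we can change $\gamma$ into $u_0\inv u_m$. Inserting letter by letter, we obtain
\[
u_0\inv\,(u_1u_1\inv)\cdots(u_{m-1}u_{m-1}\inv)\,u_m,
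\]
whose vertices lie in $Y\cap y$ because this set is a full sublattice. Transformations of types $1$ and~$0$ reduce each factor $u_{j-1}\inv u_j$ to the $j$th letter of~$\gamma'$.
\end{proof}

\begin{lemm}\label{L:Push}
With $Y$ and~$Y_0$ as in Subsection~\ref{SS:Cut}, a path in~$Y$ whose ends lie in~$Y_0$ can be changed into a path in~$Y_0$ by moves that stay in~$Y$.
\end{lemm}

\begin{proof}
A \emph{carrier} of a path is a decomposition of it into consecutive, possibly empty, subpaths that lie in spherical cosets $y_0,\dots,y_n$, where consecutive cosets are comparable or equal, and $y_0$ and~$y_n$ are the two ends viewed as cosets of empty type. Every path has a carrier, in which vertices and cosets of rank one alternate.

Assume that the largest height in a carrier is positive, and let $y=y_i$ be the first coset of that height. Let $h$ and~$h'$ be the ends of its subpath. The set
\[
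I=\{k\in Y\cap y\mid k\ge h\wedge h'\}
\]
is saturated, and $y_{i-1}$ lies in~$L(y,I)$. So $L(y,I)$ is connected by Lemma~\ref{L:Link}(i). It contains a coset comparable with or equal to~$y_{i+1}$: this is $y_{i+1}$ itself if its height is smaller, and Lemma~\ref{L:Link}(ii) provides one otherwise. Hence there is a sequence $y_{i-1}=z_1,\dots,z_m$ in~$L(y,I)$ such that consecutive terms of $z_1,\dots,z_m,y_{i+1}$ are comparable or equal.

Each of these cosets meets~$I$ in a full sublattice, which is connected in the Cayley graph, and two consecutive ones share a point of~$I$. So there is a path from $h$ to~$h'$ in~$I$ that runs successively through $z_1,\dots,z_m,y_{i+1}$. By Lemma~\ref{L:Move}, moves replace the subpath in~$y$ with this path. The new carrier has one coset fewer at the largest height, and none higher. As the heights are well-ordered, we reach in finitely many steps a carrier in which all heights are zero.

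Let $g$ be the junction of two consecutive subpaths of this carrier, and let $z$ be the smaller of their cosets. As in the proof of Lemma~\ref{L:Morse}, an active word~$u$ leads from~$g$ to $Y_0\cap z$ inside $Y\cap z$. We insert $uu\inv$ at~$g$. The path is now a concatenation of subpaths each of which lies in a spherical coset and has its ends in~$Y_0$. We apply Lemma~\ref{L:Meet} to each of them. As $Y_0$ is convex, the result lies in~$Y_0$ by Lemma~\ref{L:Stable}.
\end{proof}

\begin{lemm}\label{L:Positive}
A word that traces a path from~$1$ inside~$U_S$ can be changed into a positive word by transformations of types $0$ and~$1$.
\end{lemm}

\begin{proof}
By induction on the length, it suffices to treat a word $ut\inv$ with $u$ positive. Let $E$ be simple of color~$t$. The object $R_u\inv E$ lies in~$\DD^{\ge0}$; put $N=H^0R_u\inv E$. Since $ut\inv$ lies in~$U_S$, the object $H^0R_uN$ has no $t$-quotient. Therefore
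\[
\Hom(N,N)=\Hom(N,R_u\inv E)=\Hom(R_uN,E)=0,
\]
and $N$ is zero. By Lemma~\ref{L:Divide}, transformations of type~$1$ change~$u$ into a word that ends with~$t$, and we delete~$tt\inv$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Words}]
Let $X$ be the hull of a word that represents~$1$. It is included in $U(E_S[n])$ for some $n\ge0$, and both ends of the path lie in~$U_S$. We apply Lemma~\ref{L:Push} to $Z=E_S[n],\dots,E_S[1]$ in turn, and obtain a loop in $X\cap U_S$. By Lemmas~\ref{L:Positive} and~\ref{L:Stable}, it can be changed inside~$X$ into a positive word. A positive word that represents~$1$ is empty.
\end{proof}

\subsection{A Helly theorem}\label{SS:Helly}

Let $\delta$ be the largest cardinality of a spherical subset of~$S$.

\begin{coro}\label{C:Helly}
{\rm(i)} We have $U_S=M$ and $V_S=M\inv$ as subsets of~$G$. So all cones $gM$ and~$gM\inv$ are half-spaces.

\noindent{\rm(ii)} A finite family of convex sets has a common point as soon as every subfamily with at most $\delta+1$ members has one.
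\end{coro}

\begin{proof}
(i) The inclusion $M\subseteq U_S$ is clear. The converse follows from Lemma~\ref{L:Positive}, since $\Sal(U_S)$ is connected. The second equality is dual.

(ii) Take a minimal subfamily $X_1,\dots,X_m$ with no common point; we may assume $m\ge2$. By Proposition~\ref{P:Main} and the nerve theorem, the union of the complexes~$\Sal(X_i)$ has the homotopy type of a sphere of dimension~$m-2$. It is a subcomplex of~$\Sal(G)$, which is contractible of dimension~$\delta$, so it has no homology in degrees at least~$\delta$. Hence $m\le\delta+1$.
\end{proof}

The bound is attained by the cones~$sM$, $s\in S$, when $S$ is not spherical but all its proper subsets are.

\subsection{Further remarks}\label{SS:Further}

A natural way to show that a word cannot be emptied by special transformations would be to trap it in a region that these transformations preserve and in which it is not null-homotopic. Fragments of the Cayley graph bounded by a common multiple are used as such regions in~\cite[Section 1.2]{DG}. By Proposition~\ref{P:Main}, no intersection of half-spaces can serve this purpose. On the other hand, two examples show why Proposition~\ref{P:Words} falls short of Property~H. First, special transformations do not explore the whole hull.

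\begin{exam}
Take $S=\{s,t\}$ with $m_{st}=\infty$. No special transformation applies to~$s\inv t$. However, if $V(Z)$ contains $1$, $s$ and~$t$, then $H^0Z$ has no simple subobject, so $Z\in\DD^{\ge1}$ and $ts\in V(Z)$. After translating by~$s\inv$, this shows that the hull of~$s\inv t$ contains~$s\inv ts$.
\end{exam}

Second, the proof of Lemma~\ref{L:Push} needs the saturation of~$I$, and therefore access to elements above $h\vee h'$.

\begin{exam}
In type~$A_4$, with generators $1,2,3,4$, take $T=\{1,2,3\}$. Let $E$ be simple of color~$4$ and weight~$1$, and put $Z=E\oplus(R_{123}\inv E)^{\oplus2}$ and $b=322312$. A direct computation gives $v=(5/4,1/2,-1/4)$ at the identity, $v_3>0$ at the generator~$3$, and $v_2(b)=-1/2$. The only generator that left-divides~$b$ is~$3$. So the complex~$K$ of the interval from the identity to~$b$ has an isolated vertex and at least one other vertex, and it is disconnected. Here the letter~$1$ is active at the identity and leaves the interval.
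\end{exam}

Thus the only insertions that remain to be eliminated are those of factors~$ss\inv$ lying in the hull. We do not know whether this is always possible.

\end{document}
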